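# Rademacher's conjecture in rank one: the underlying spaces of congruence orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many congruence arithmetic hyperbolic 3-orbifolds have underlying space $S^3$, and that there are only finitely many congruence link complements in $S^3$. More generally, in every rank one simple Lie group, only finitely many congruence lattices are generated by a bounded number of elements together with arbitrarily many elliptic, parabolic and short loxodromic elements. Apart from finitely many exceptions, the simplicial volume of the compactified underlying space of a congruence orbifold is comparable to its Riemannian volume.

## 1. Introduction

Let $X$ be a rank one symmetric space of noncompact type, of real dimension $n\ge2$, scaled to have curvature at most $-1$. Let $G$ be the identity component of its isometry group. For a lattice $\Gamma<G$, write $O=X/\Gamma$ for the underlying metric space of the quotient orbifold, and $\bar O$ for its compactification by one point at each cusp. Fundamental groups are always those of topological spaces, not of orbifolds. The space $\bar O$ is a closed oriented pseudomanifold, so it has a simplicial volume $\|\bar O\|$. Lattices are counted up to conjugacy.

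Rademacher conjectured that the modular group has only finitely many congruence subgroups of genus zero. The three-dimensional analogue asks whether a fixed space, such as $S^3$, underlies only finitely many congruence orbifolds. This question motivates the work of Alpert and Belolipetsky [AB]. They show that, for closed orbifolds, finiteness would follow from the nonexistence of certain expander-like triangulations. We prove finiteness by a different method, in all dimensions.

The translation length of $\gamma\in G$ is $\inf_x d(x,\gamma x)$. It is zero for elliptic and parabolic elements. Call a subgroup of $G$ **$(m,r)$-generated** if it is generated by at most $m$ arbitrary elements together with *any number* of elements of translation length at most $r$.

**Theorem A.** *For all $m,r\ge0$, only finitely many congruence lattices in $G$ have an $(m,r)$-generated subgroup of finite index.*

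**Theorem B.** *There is $c=c(X)>0$ such that $\|\bar O\|\ge c\operatorname{vol}(O)$ for all but finitely many congruence lattices in $G$.*

The lattices may be cocompact or not, and their fields of definition are unrestricted. Theorem B is sharp up to the constant (see §7).

**Corollary C.**

1. *For each $m$, only finitely many congruence lattices have $\pi_1(O)$ or $\pi_1(\bar O)$ finite or generated by $m$ elements. In particular, a given topological space underlies only finitely many congruence orbifolds $X/\Gamma$.*
2. *Only finitely many congruence hyperbolic 3-manifolds are link complements in $S^3$. The same holds for link complements in all closed orientable 3-manifolds of Heegaard genus at most a given $g$.*
3. *The $(m,r)$-generated arithmetic lattices in $G$, congruence or not, fall into finitely many commensurability classes. In particular, this holds for the arithmetic lattices generated by torsion.*
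4. *In each dimension, only finitely many congruence complex ball quotients are unirational.*
5. *With finitely many exceptions, every triangulation of the space $\bar O$ of a congruence lattice has at least $c\operatorname{vol}(O)$ top-dimensional simplices.*

By (5), the triangulations with $\operatorname{vol}(O)^{1+\delta}$ simplices constructed in [AB] are, for congruence orbifolds, nearly optimal among all triangulations of the underlying space.

### Previous results

*Dimension two.* Rademacher's conjecture was proved by Dennin [De]. Zograf [Zo] gave a linear lower bound for the genus. Long, Maclachlan and Reid [LMR] treated all congruence Fuchsian groups, and Frączyk and Raimbault [FR] found the asymptotics of the genus.

*Reflection groups.* Arithmetic reflection groups fall into finitely many commensurability classes, by Agol–Belolipetsky–Storm–Whyte [ABSW] and Nikulin [Ni]. Fisher and Hurtado [FH] gave another proof and pointed to real and complex hyperbolic lattices generated by torsion as a further target. In each fixed dimension, the reflection case follows from C(3) applied to rotation subgroups.

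*Dimension three.* Maclachlan and Martin [MM] proved finiteness for arithmetic Kleinian groups generated by two elliptic elements. Belolipetsky's preprint [Be] announced finiteness of commensurability classes of cocompact arithmetic Kleinian groups generated by torsion. Its argument uses a non-expansion property of triangulations; the later paper [AB] treats this as an open problem and states the resulting finiteness only conditionally. The *principal* congruence link complements were enumerated by Baker, Goerner and Reid [BGR]. Finiteness for all congruence link complements is the three-dimensional Rademacher conjecture of Baker and Reid [BR], which C(2) proves.

*Bounded rank.* Biringer and Souto [BS] proved finiteness of commensurability classes of closed arithmetic 3-manifolds with bounded rank and injectivity radius bounded below. A recent preprint of Zevenbergen [Ze], whose full text I have not seen, also concerns arithmetic hyperbolic manifolds of bounded rank. I claim no priority for the real hyperbolic case of C(3) in which the total number of generators is bounded. For the topological applications it is essential that the number of short generators is unbounded.

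### Method

In §3, strong approximation shows that the short elements at a point of a congruence orbifold either generate an elementary group or preserve a totally geodesic suborbifold from a finite list. A quantitative result of this kind for $\mathrm{PGL}_2$ is due to Belolipetsky and Hurtado [BH]. Strong approximation was applied to limits of congruence subgroups of a fixed lattice in the arXiv version of [A+].

In §§4–5 we collapse a well separated family of these suborbifolds. The resulting space is locally Gromov hyperbolic, with a universal constant, on an arbitrarily large scale. We then apply the Cartan–Hadamard theorem, as in the small cancellation theory of Delzant and Gromov [DG].

In §6 we construct a bounded cocycle that detects the fundamental class. The construction is in the spirit of [Mi] and [BBFS], but it is elementary and needs no bounded geometry.

## 2. Conventions and quoted results

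Balls are closed. Put $(a|b)_p=\frac12(d(p,a)+d(p,b)-d(a,b))$. A metric space is $\delta$-hyperbolic if
$$(a|c)_p\ge\min\{(a|b)_p,(b|c)_p\}-\delta$$
for all $a,b,c,p$. Subsets carry the restricted metric. A *subspace* of $X$ is a complete connected totally geodesic submanifold.

A discrete group $H<G$ is *elementary* if it is finite, *parabolic* (it preserves each horosphere about a point of $\partial X$), or *axial* (it preserves a line and acts cocompactly on it). A nonelementary group contains a nonabelian free group and fixes no point of $\partial X$. The *span* of an axial or nonelementary group is the smallest subspace whose boundary contains its limit set.

Call $H$ **small** if it is finite, parabolic, or axial with span $Y$ and $\operatorname{diam}(Y/H)\le1$.

Let $\Gamma_Y$ be the stabilizer in $\Gamma$ of a subspace $Y$, and put
$$\Gamma_R(x)=\langle\gamma\in\Gamma: d(x,\gamma x)\le R\rangle .$$
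A point $x$ is *$T$-thick* if $\Gamma_T(x)=1$. We use the same letter for a point of $X$ and its images in quotients. We will often use the following observation.

**(2.1)** *If $\Gamma_{4\rho}(x)\subset H\subset\Gamma$, then $X/H\to X/\Gamma$ restricts to an isometry between the balls of radius $\rho$ about $x$.*

Indeed, if $a,b\in B_X(x,\rho)$ and $d(a,\gamma b)\le d(a,b)$, then $d(x,\gamma x)\le4\rho$.

**Arithmetic lattices.** A lattice $\Gamma$ is *arithmetic* if it is commensurable with $\phi(\mathbf G(\mathbb Z))$. Here $\mathbf G$ is the restriction of scalars to $\mathbb Q$ of a simply connected, absolutely almost simple group over a number field $k$, and $\phi:\mathbf G(\mathbb R)\to G$ is a surjection with compact kernel. It is *congruence* if $\{g\in\mathbf G(\mathbb Q):\phi(g)\in\Gamma\}$ contains a principal congruence subgroup.

Every arithmetic lattice lies in a maximal one, and maximal ones are congruence. Moreover, $\Gamma$ is naturally a subgroup of $\mathbf G^{\rm ad}(\mathbb Q)$ and preserves a $\mathbb Z$-lattice in the $\mathbb Q$-Lie algebra of $\mathbf G$. See [BP, §1] for these facts.

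Besides classical Lie theory, we use five theorems.

**(AM) Arithmetic Margulis lemma** [FHR1]. There is $\varepsilon=\varepsilon(X)>0$ such that $\Gamma_{\varepsilon[k:\mathbb Q]}(x)$ is elementary for every arithmetic $\Gamma$ and every $x$.

**(SA) Strong approximation** [No, §5], [We]. Let $\mathbf S$ be a connected, simply connected, semisimple $\mathbb Q$-group. A Zariski dense subgroup of an arithmetic subgroup of $\mathbf S(\mathbb Q)$ has open closure in $\mathbf S(\mathbb A_f)$.

**(BD) Borel density** [A+, Theorem 2.9]. An invariant random subgroup of $G$ is almost surely trivial or Zariski dense in the real group $G$.

**(CH) Cartan–Hadamard** [Co, Theorem A.1]. Let $\sigma>10^7\delta_0$. Suppose every ball of radius $\sigma$ in a length space is $\delta_0$-hyperbolic, and its fundamental group is normally generated by loops of diameter less than $10^{-5}\sigma$. Then the space is $300\delta_0$-hyperbolic.

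**(KW) Free subgroups** [KW, Theorem 1]. For each $m$ there is $C_m$ with the following property. If an $m$-generated group acts isometrically on a $\delta$-hyperbolic geodesic space, $\delta>0$, and every nontrivial element moves every point by more than $C_m\delta$, then the group is free.

## 3. A Margulis lemma for congruence lattices

**Proposition 3.1.** *Fix $R$. Let $\Gamma$ range over congruence lattices and $x$ over points for which $\Gamma_R(x)$ is nonelementary. Let $Y$ be the span of $\Gamma_R(x)$. Then the orbifolds $Y/\Gamma_Y$ have finite volume and fall into finitely many isometry classes.*

*Proof.* Let $\Sigma=\{\gamma\in\Gamma:d(x,\gamma x)\le R\}$ and $\Delta=\langle\Sigma\rangle$. Let $V$ be the $\mathbb Q$-Lie algebra of $\mathbf G$, so that $\Delta\subset \mathrm{GL}(V)$.

*Step 1: up to linear isomorphism there are finitely many pairs $(V,\Delta)$.*

By (AM), $N=\dim V$ is bounded in terms of $R$. We have $V\otimes\mathbb R=\mathfrak g\oplus\mathfrak k$, where $\mathfrak g=\operatorname{Lie}G$ and $\Gamma$ acts orthogonally on the compact Lie algebra $\mathfrak k$. So, for a suitable norm, the operator norms of the elements of $\Sigma$ are bounded in terms of $R$. Since $\Gamma$ preserves a lattice in $V$, the traces of words of bounded length in $\Sigma$ are bounded integers.

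The Zariski closure of $\Delta$ in $G$ is reductive. Otherwise its unipotent radical would fix a unique point of $\partial X$, and $\Delta$ would fix that point. Hence $\mathfrak g$ is a semisimple $\Delta$-module. So is $\mathfrak k$, and therefore so is $V$. The algebra $\mathcal A\subset\operatorname{End}(V)$ spanned by $\Delta$ is thus semisimple, and the form $\operatorname{tr}_V(ab)$ on it is nondegenerate.

The spans of the words of length at most $\ell$ increase strictly with $\ell$ until they equal $\mathcal A$. So $\mathcal A$ has a basis $w_1=1,w_2,\dots$ of words of length at most $N^2$. Consider the integers $\operatorname{tr}(w_iw_jw_l)$ and the set of integer vectors $(\operatorname{tr}(\gamma w_i))_i$ for $\gamma\in\Sigma$. There are finitely many possibilities for these data. By nondegeneracy they determine the algebra $\mathcal A$, its subset $\Sigma$, and the character of $V$. A module over a semisimple $\mathbb Q$-algebra is determined by its character. This proves Step 1.

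*Step 2: an arithmetic group depending only on $(V,\Delta)$ maps into $\Gamma$.*

Let $\mathbf H$ be the identity component of the Zariski closure of $\Delta$ in $\mathrm{GL}(V)$. It is a reductive $\mathbb Q$-group. Let $\mathbf S$ be the simply connected cover of $[\mathbf H,\mathbf H]$, and let $\tilde\Delta$ be the preimage of $\Delta$ in $\mathbf S(\mathbb Q)$.

The commutator map of $\mathbf H$ lifts to a $\mathbb Q$-morphism $\mathbf H\times\mathbf H\to\mathbf S$. So the image of $\tilde\Delta$ contains the commutator subgroup $\Delta'$ of $\Delta\cap\mathbf H$, and $\tilde\Delta$ is Zariski dense in $\mathbf S$. It preserves a lattice in $V$, so it lies in an arithmetic subgroup. By (SA), its closure $U$ in $\mathbf S(\mathbb A_f)$ is compact and open. Hence
$$\Lambda=\mathbf S(\mathbb Q)\cap U$$
is a lattice in $\mathbf S(\mathbb R)$. Both $\mathbf S$ and $\Lambda$ depend only on $(V,\Delta)$.

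Since $\mathbf H\subset\mathbf G^{\rm ad}$ and $\mathbf S$ is simply connected, the map $\mathbf S\to\mathbf G^{\rm ad}$ lifts to a $\mathbb Q$-morphism $\iota:\mathbf S\to\mathbf G$. As $\Gamma$ is congruence, the subgroup $\{g\in\mathbf G(\mathbb Q):\phi(g)\in\Gamma\}$ is open, hence closed, in the congruence topology. It contains $\iota(\tilde\Delta)$, and $\tilde\Delta$ is dense in $\Lambda$. Therefore $\phi\iota(\Lambda)\subset\Gamma$.

*Step 3: $\mathbf S(\mathbb R)$ acts transitively on $Y$.*

By the Karpelevich–Mostow theorem, the connected semisimple group $\mathbf S(\mathbb R)$ has a totally geodesic orbit $Y'$ in $X$. The group $\Delta'$ preserves $Y'$. Being an infinite normal subgroup of $\Delta$, it has the same limit set as $\Delta$. So $Y\subset Y'$.

The stabilizer of $Y$ is the normalizer of the Lie algebra generated by the infinitesimal transvections along $Y$. This is an algebraic condition satisfied by $\Delta$, so $\mathbf S(\mathbb R)$ preserves $Y$. Thus $Y=Y'$.

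Consequently $Y$ is the symmetric space of $\mathbf S(\mathbb R)$, up to a scale factor. There are finitely many possible scale factors, since $X$ has finitely many isometry types of subspaces. So $Y/\Lambda$ has finite volume and lies in a finite list. The group of isometries of $Y$ induced by $\Gamma_Y$ is discrete and contains the image of $\Lambda$. A lattice in $\operatorname{Isom}(Y)$ lies in only finitely many discrete groups [Wa]. ∎

Suppose a discrete group $H$ preserves a subspace $Y$ and $Y/H$ has finite volume. A **core** of $Y/H$ is the compact set obtained by removing disjoint open horoball neighbourhoods of the cusps, chosen so that their boundary cross-sections have intrinsic diameter at most $1$. If $Y/H$ is compact, its core is $Y/H$.

**Corollary 3.2.** *There is a function $F(R)\ge R$ with the following property. If $\Gamma$ is congruence and $\Gamma_R(x)$ is not small, with span $Y$, then $Y/\Gamma_Y$ has finite volume and has a core contained in the ball of radius $F(R)$ about $x$ in $X/\Gamma_Y$.*

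*Proof.* Let $y$ be the point of $Y$ nearest to $x$. The generators of $\Gamma_R(x)$ move $y$ by at most $R$.

At distance $t$ from $Y$, projection to $Y$ contracts lengths by a factor of at least $\cosh t$. If $d(x,Y)$ were large in terms of $R$, the generators would therefore move $y$ by less than both $1$ and the Margulis constant. Then $\Gamma_R(x)$ would be small. So $d(x,y)$ is bounded in terms of $R$.

If $Y$ is a line, then $Y/\Gamma_Y$ has diameter at most $R$. Otherwise, fix a core for each orbifold in the finite list of Proposition 3.1. These cores have bounded diameter. The point $y$ is within distance $R$ of the core, because otherwise all the generators would preserve the horoball containing $y$. ∎

The next statement is a special case of [FHR2, Theorem A]. We include a short proof, following the argument for $\mathrm{PGL}_2$ in [BH].

**Corollary 3.3.** *For every $T$, and all but finitely many congruence lattices, the $T$-thick points make up at least half the volume of $O$.*

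*Proof.* Let $\Gamma_i$ be pairwise nonconjugate congruence lattices. By Proposition 3.1 there are $R_i\to\infty$ such that, for large $i$, no group $(\Gamma_i)_{R_i}(x)$ has span $X$. Each of these groups therefore preserves either a point of $X\cup\partial X$ or the closure of a proper subspace. Such sets form a compact family in the Hausdorff topology on $X\cup\partial X$. Hence every Chabauty limit of conjugates of the $\Gamma_i$ preserves such a set, and is not Zariski dense.

Any weak limit of the invariant random subgroups associated with the $\Gamma_i$ is supported on these Chabauty limits. By (BD) it is trivial. As $G$ has no small subgroups, the closed subgroups with no nontrivial element moving a given base point by at most $T$ form a neighbourhood of the trivial subgroup. So the proportion of $T$-thick points tends to $1$. ∎

## 4. Local models

*Collapsing* a compact subset $K$ of a metric space means identifying it to a point and using the metric
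$$\min\{d(a,b),\ d(a,K)+d(b,K)\}.$$

**Lemma 4.1.** *There is an absolute constant $\delta_0\ge1$ such that the following spaces are $\delta_0$-hyperbolic:*

*(a) $X/H$ with a core $K$ of $Y/H$ collapsed, where $H$ is discrete, preserves a subspace $Y$, and $Y/H$ has finite volume;*

*(b) $X/H$, where $H$ is small.*

*Proof.* All implied constants are absolute, and $\approx$ means equality up to $O(1)$. Call a symmetric real function $u$ *tree-like* if $u(a,c)\ge\min\{u(a,b),u(b,c)\}-O(1)$. We use two facts.

- If $\frac12(h(a)+h(b)-d(a,b))$ is tree-like for some function $h$, then $d$ is $O(1)$-hyperbolic. This is the usual change of base point argument: a tree-like $u$ satisfies
$$u(a,b)+u(c,e)\ge\min\{u(a,c)+u(b,e),\ u(a,e)+u(b,c)\}-O(1),$$
and $h$ cancels from this inequality.
- If $u$ is tree-like and $H$-invariant on $X$, then $\bar u(a,b)=\sup_{\gamma\in H}u(a,\gamma b)$, when finite, is tree-like on $X/H$. To see this, apply the inequality to $a,\gamma b,\gamma\gamma'c$.

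(a) For $a\in X$, let $a_Y$ be the nearest point of $Y$, and put $t(a)=d(a,Y)$. We use the standard estimates for projection to a convex set [CDP, Ch. 10]. For $y\in Y$,
$$d(a,y)\approx t(a)+d(a_Y,y).$$
Also, for an absolute constant $C$,
$$d(a,b)\ge t(a)+t(b)+d(a_Y,b_Y)-C\quad\text{whenever } d(a_Y,b_Y)>C .$$

Put $v(a,b)=\max\{0,\frac12(t(a)+t(b)-d(a,b))\}$. Then $v(a,b)>0$ implies $d(a_Y,b_Y)\le C$. The function $v$ is tree-like: if $v(a,b)$ and $v(b,c)$ are both positive, then on these three points $v$ agrees up to $O(1)$ with the Gromov product at $b_Y$.

Now pass to $X/H$, and let $e(a,b)$ be the distance between $a_Y$ and $b_Y$ in $Y/H$. The function $\bar v$ is tree-like, and
$$d(a,b)\approx t(a)+t(b)+e(a,b)-2\bar v(a,b),\qquad \bar v(a,b)>0\ \Rightarrow\ e(a,b)\le C. \tag{4.1}$$
Indeed, if $\bar v(a,b)>0$, then $d(a,b)=t(a)+t(b)-2\bar v(a,b)$ exactly. If $\bar v(a,b)=0$, then all lifts satisfy $d(a,b)\approx t(a)+t(b)+d(a_Y,b_Y)$, and we take the infimum.

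Put $|a|=d(a_Y,K)$ and $u(a,b)=\max\{0,\frac12(|a|+|b|-e(a,b))\}$. If $a_Y$ and $b_Y$ lie in the same cusp of $Y/H$, then $u(a,b)\approx\min\{|a|,|b|\}$, because the cross-sections have diameter at most $1$. Otherwise every path between them in $Y/H$ meets $K$, and $u(a,b)=0$. So $u$ is tree-like.

We have $d(a,K)\approx t(a)+|a|$. By (4.1), the Gromov product at the collapsed point is therefore
$$\max\{0,\tfrac12(d(a,K)+d(b,K)-d(a,b))\}\approx u(a,b)+\bar v(a,b).$$
It remains to check that $u+\bar v$ is tree-like. There are three cases.

- If $\bar v(a,b)=\bar v(b,c)=0$, use the inequality for $u$.
- If $\bar v(a,b)>0=\bar v(b,c)$, then $e(a,b)\le C$, so $u(a,c)\approx u(b,c)=(u+\bar v)(b,c)$. The case with $a$ and $c$ exchanged is the same.
- If both are positive, all three values of $u$ are $\approx|b|$. Use the inequality for $\bar v$.

(b) If $H$ is finite, let $h$ be the distance to a fixed point. If $H$ is parabolic, let $h$ be an invariant Busemann function. Then $\frac12(h(a)+h(b)-d(a,b))$ is a Gromov product on $X$, or a limit of Gromov products shifted by constants. It is tree-like and $H$-invariant, so the two facts above apply. If $H$ is small and axial, use (a): collapsing $Y/H$ changes distances by at most $1$. ∎

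## 5. Passing to a hyperbolic space

**Proposition 5.1.** *For every $L\ge1$ there is $T\ge4L$, depending only on $X$ and $L$, with the following property. For every congruence lattice there are a proper geodesic space $Z$ and a 1-Lipschitz surjection $q:O\to Z$ such that:*

*(i) every ball of radius $L$ in $Z$ is $\delta_0$-hyperbolic;*

*(ii) if $x$ is $T$-thick, then $q^{-1}B(qx,L)=B(x,L)$ and $q$ is isometric on this ball.*

*Proof.* Define increasing scales by
$$R_1=4L,\qquad \rho_j=F(R_j)+4L,\qquad R_{j+1}=12\rho_j .$$
Call $x\in O$ *bad* if $\Gamma_{R_1}(x)$ is not small. Points deep in the cusps are not bad.

Let $x$ be bad, and fix a lift of it to $X$. The spans $Y_j$ of the groups $\Gamma_{R_j}(x)$ increase and have dimensions between $1$ and $n$. So there is a least $j=j(x)\le n$ with $Y_j=Y_{j+1}$. Write $Y=Y_j$ and $\rho(x)=\rho_j$. The group $\Gamma_{R_j}(x)$ is not small: for $j=1$ this is the definition of a bad point, and for $j>1$ we have $\dim Y\ge2$. Also $\Gamma_{12\rho(x)}(x)\subset\Gamma_Y$. By (2.1) and Corollary 3.2, we obtain:

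**(5.1)** *The ball $B_O(x,3\rho(x))$ is isometric to the corresponding ball in $X/\Gamma_Y$. Under this identification, $Y/\Gamma_Y$ has a core $K_x\subset B(x,\rho(x)-4L)$.*

For $j=n,n-1,\dots,1$ in turn, choose a maximal family of bad points with $j(x)=j$ whose balls $B(x,\rho(x))$ are disjoint from each other and from all balls chosen earlier. This gives finitely many points $x_i$. Put $K_i=K_{x_i}$.

The sets $K_i$ are pairwise more than $8L$ apart. For any bad $x$, maximality shows that $B(x,\rho(x))$ meets a chosen ball of at least the same radius. Hence
$$d(x,x_i)\le2\rho(x_i)\quad\text{for some } i. \tag{5.2}$$

Let $Z$ be obtained from $O$ by identifying each $K_i$ to its own point, with the quotient length metric. It is proper and geodesic. To prove (i), take $x\in O$.

Suppose first that $d(x,K_i)\le2L$ for some $i$. Then $B(qx,L)$ lies in the image of the $3L$-neighbourhood of $K_i$. Distances in this image are at most $6L$, and they are unaffected by the other cores. By (5.1), this image is isometric to a subset of a model from Lemma 4.1(a).

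Suppose next that $d(x,K_i)>2L$ for all $i$. Then $q^{-1}B(qx,L)=B(x,L)$, and collapsing does not change distances in this ball.

- If $x$ is not bad, (2.1) identifies the ball with a ball in $X/\Gamma_{4L}(x)$, and Lemma 4.1(b) applies.
- If $x$ is bad, (5.2) gives $B(x,L)\subset B(x_i,3\rho(x_i))$ for some $i$. Collapsing $K_i$ does not change its metric, so by (5.1) it is again isometric to a subset of a model from Lemma 4.1(a).

This proves (i). Finally, take $T=R_1+2(\rho_n+2L)$. A $T$-thick point is more than $\rho_n+2L$ from every bad point, hence more than $2L$ from every $K_i$. This gives (ii). ∎

Put $\delta=300\delta_0$.

**Proposition 5.2.** *If $L>2\cdot10^7\delta_0$, there is a regular covering $W\to Z$, with deck group $Q$, such that:*

*(i) every loop contained in a ball of radius $L$ in $Z$ lifts to a loop;*

*(ii) balls of radius $L/2$ in $W$ map isometrically onto balls in $Z$, and every nontrivial element of $Q$ moves every point by more than $L$;*

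*(iii) $W$ is geodesic and $\delta$-hyperbolic.*

*Proof.* Let $\mathcal N$ be the normal subgroup of $\pi_1(Z)$ generated by the loops of diameter at most $20\delta_0$. It contains all loops in small balls, so the corresponding covering $W$ exists. Give $W$ the lifted length metric. It is complete and locally compact, hence geodesic.

Take a loop in $B(z,L)$. Subdivide it into arcs of diameter at most $1$, and join the subdivision points to $z$ by geodesics. These geodesics lie in the $\delta_0$-hyperbolic set $B(z,L)$. So two consecutive ones, parametrized from $z$ and stopped at their endpoints, stay within $4\delta_0+1$ of each other. Joining them by geodesics at unit time intervals expresses the loop as a product of conjugates of loops of diameter at most $20\delta_0$. This proves (i).

A geodesic between two points of $B(z,L/2)$ stays in $B(z,L)$. A path of length at most $L$ from $w$ to a translate of $w$ projects to a loop in a ball of radius $L$. So (i) implies both parts of (ii).

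The group $\pi_1(W)=\mathcal N$ is normally generated by the lifts of the loops defining $\mathcal N$. By (ii), these lifts have diameter at most $20\delta_0$. Now (CH), with $\sigma=L/2$, gives (iii). ∎

## 6. A bounded cocycle

Let $\xi_0,\dots,\xi_n$ be unit vectors forming the vertices of a positively oriented regular simplex centred at $0\in\mathbb R^n$. The *colour* of a vector $\eta$ is the least $i$ maximizing $\langle\eta,\xi_i\rangle$.

No unit vector has all these inner products equal. By compactness, there is $\alpha=\alpha(n)>0$ such that any $n+1$ unit vectors of distinct colours include two at an angle of at least $\alpha$. Choose $A>0$ such that two segments $[p,y]$ and $[p,y']$ in $X$ making an angle of at least $\alpha$ satisfy $(y|y')_p\le A$. Put
$$D=A+7\delta,\qquad s=10D .$$
These constants do not depend on $L$ or $\Gamma$.

In this section, $Q$ acts freely and isometrically on a $\delta$-hyperbolic geodesic space $W$. Let $P\subset W$ be an invariant set whose points are pairwise at least $s$ apart. Assume that each $B(p,s)$, for $p\in P$, is isometric to a ball of radius $s$ in $X$, centre to centre, and that these balls are oriented $Q$-invariantly.

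Fix $p\in P$. For $a\in P\setminus\{p\}$, define its *shadow*
$$S_p(a)=\{z:(p|z)_a\le D\}=\{z:(z|a)_p\ge d(p,a)-D\}.$$
Let $\sim_p$ be the equivalence relation on $W$ generated by lying in a common shadow. The next lemma says that chains of overlapping shadows cannot wander far.

**Lemma 6.1.** *If $z\sim_pz'$ and $z\ne z'$, then $(z|z')_p\ge8D$. In particular, a point at distance less than $8D$ from $p$ is equivalent only to itself.*

*Proof.* All Gromov products are at $p$, and $|a|=d(p,a)$. Call two points of $P\setminus\{p\}$ adjacent if their shadows meet. We claim that if $\mathcal F$ is a finite connected set and $a\in\mathcal F$ minimizes $|a|$, then
$$(a|b)\ge|a|-D-2\delta\qquad\text{for all }b\in\mathcal F. \tag{6.1}$$

We use induction on the size of $\mathcal F$. The case $b=a$ is clear. Otherwise, let $\mathcal F'$ be the component of $\mathcal F\setminus\{a\}$ containing $b$. Let $a'\in\mathcal F'$ minimize $|a'|$, and let $b'\in\mathcal F'$ be adjacent to $a$. A common point of their shadows gives
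$$(a|b')\ge|a|-D-\delta. \tag{6.2}$$
By induction, $(a'|b')$ and $(a'|b)$ are at least $|a'|-D-2\delta$. Hence $(a|a')\ge|a|-D-3\delta$, and
$$s\le d(a,a')\le|a'|-|a|+2D+6\delta .$$
So $|a'|\ge|a|+2\delta$. It follows that $(b'|b)\ge|a'|-D-3\delta\ge|a|-D-\delta$. Together with (6.2), this proves (6.1).

Now $z$ and $z'$ lie in shadows of members of one finite connected set. By (6.1), both $(z|a)$ and $(z'|a)$ are at least $|a|-D-3\delta$. Hence $(z|z')\ge s-D-4\delta\ge8D$. The last assertion follows because $(z|z')\le d(p,z)$. ∎

Identify the tangent space at $p$ with $\mathbb R^n$ by an orientation-preserving isometry. Choose a representative of each $\sim_p$-class and a geodesic from $p$ to it. Write $z^*$ for the representative of the class of $z$. Let $\kappa_p(z)$ be the colour of the initial vector of the geodesic to $z^*$, and put $\kappa_p(p)=0$. Since $Q$ acts freely, these choices can be made equivariantly in $p$.

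Define $e_p(z_0,\dots,z_n)$ to be the sign of $(\kappa_p(z_0),\dots,\kappa_p(z_n))$ if this is a permutation of $(0,\dots,n)$, and $0$ otherwise. Then $e_p$ is an alternating cocycle. Indeed, its coboundary is an alternating function of $n+2$ colours, and only $n+1$ colours exist.

**Lemma 6.2.** *If $e_p(z_0,\dots,z_n)\neq0$, then $(z_i|z_j)_p\le D-2\delta$ for some $i\ne j$.*

*Proof.* Suppose all these products exceed $D-2\delta$. Then $d(p,z_i)>D-2\delta$. So $(z_i|z_i^*)_p>D-2\delta$, either because $z_i^*=z_i$ or by Lemma 6.1.

Let $y_i$ be the point at distance $D-2\delta$ from $p$ on the chosen geodesic to $z_i^*$. Applying hyperbolicity along the chain $y_i,z_i^*,z_i,z_j,z_j^*,y_j$ gives
$$(y_i|y_j)_p\ge D-6\delta>A .$$
So the initial vectors make pairwise angles less than $\alpha$, and their colours are not all distinct. ∎

**Lemma 6.3.** *For every $(z_0,\dots,z_n)\in W^{n+1}$, at most $n^3$ points $p\in P$ have $e_p(z_0,\dots,z_n)\ne0$.*

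*Proof.* For such a $p$, take $i,j$ from Lemma 6.2 and a third index $l$, which exists because $n\ge2$. By hyperbolicity, after possibly exchanging $i$ and $j$,
$$(z_i|z_j)_p\le D-\delta,\qquad (z_i|z_l)_p\le D-\delta. \tag{6.3}$$
There are fewer than $n^3$ ordered triples of distinct indices. So it suffices to show that each triple occurs for at most one such $p$.

Suppose one triple occurs for distinct points $p$ and $a$, with $d(z_i,p)\le d(z_i,a)$. Then $(z_i|p)_a\ge s/2>D$. On the other hand, (6.3) at $a$ gives
$$\min\{(z_i|p)_a,(p|z_j)_a\}\le(z_i|z_j)_a+\delta\le D .$$
Hence $z_j\in S_p(a)$. Likewise $z_l\in S_p(a)$. Thus $\kappa_p(z_j)=\kappa_p(z_l)$ and $e_p(z_0,\dots,z_n)=0$, a contradiction. ∎

Consequently
$$\omega=\sum_{p\in P}e_p$$
is a well-defined $Q$-invariant cocycle on $W^{n+1}$ with $|\omega|\le n^3$. It defines a class $[\omega]\in H^n(Q;\mathbb R)$.

## 7. Proofs of the main results

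Given $m$ and $r$, fix
$$L>\max\{2\cdot10^7\delta_0,\ 2s,\ r+1,\ C_m\delta\},$$
and take $T$ from Proposition 5.1. Discard the finitely many lattices excluded by Corollary 3.3. Let $\Gamma$ be any other congruence lattice, and construct $q:O\to Z$, $W$ and $Q$ as in §5.

Let $P_0$ be a maximal set of $T$-thick points of $O$ that are pairwise at least $s$ apart. It is finite, and the balls of radius $s$ about its points cover the $T$-thick part. So
$$|P_0|\ge\frac{\operatorname{vol}(O)}{2\operatorname{vol}B_X(s)} .\tag{7.1}$$
Let $P\subset W$ be the preimage of $q(P_0)$. By (2.1), Proposition 5.1(ii) and Proposition 5.2(ii), the hypotheses of §6 hold, with orientations inherited from $O$. Let $\omega$ be the resulting cocycle.

**Transferring $\omega$ to $\bar O$.** Choose a core $O_0$ of $O$ containing the $(s+1)$-neighbourhood of $P_0$. The space $\bar O$ is obtained from $O_0$ by coning off each cusp cross-section.

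Pull back $W\to Z$ to a principal $Q$-covering $E_0\to O_0$, with its equivariant map $f:E_0\to W$. The cross-sections have diameter at most $1$, so this covering is trivial over each of them. It therefore extends to a principal $Q$-covering $E\to\bar O$. Extend $f$ equivariantly to $E$, as a map of sets, by sending each lifted open cone to a point in the image of its base.

For a singular $n$-simplex of $\bar O$, lift it to $E$ and evaluate $\omega$ on the $f$-images of its vertices. This defines a singular cocycle $\omega_O$ with $|\omega_O|\le n^3$. It represents the pullback of $[\omega]$ under the classifying map $\bar O\to BQ$ of $E$.

**Lemma 7.1.** $\langle\omega_O,[\bar O]\rangle=|P_0|$.

*Proof.* Take a fine triangulation of $O_0$, cone it off, and lift it to $E$. The vertices of each lifted simplex have $f$-image of diameter at most $1$. By Lemma 6.2, $e_p$ vanishes on the simplex unless this image lies in $B(p,D)$. In particular, the cone simplices contribute nothing. By equivariance, it suffices to show that for each fixed $p\in P$, the sum of $e_p$ over the positively oriented $n$-simplices of $E$ is $1$.

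This is Sperner's lemma. Near $p$, the map $f$ identifies $E$ with a ball in $X$. By Lemma 6.1, $\kappa_p(z)$ is the colour of $\exp_p^{-1}(z)$ whenever $d(p,z)<8D$. Define $\Phi:B(p,2D)\to\mathbb R^n$ by sending each vertex $z$ of a simplex meeting this ball to $\xi_{\kappa_p(z)}$, and extending affinely.

A unit vector of colour $i$ has inner product at least $1/n$ with $\xi_i$. So, if the triangulation is fine enough, $\langle\Phi(y),\exp_p^{-1}(y)\rangle>0$ on the boundary sphere. Thus $\Phi$ has degree $1$ over $0$. The preimages of $0$ are exactly the barycentres of the $n$-simplices carrying all $n+1$ colours. The local degree at each of them is the value of $e_p$. ∎

**Proof of Theorem B.** Take $m=1$ and $r=0$ above. By Lemma 7.1, the bound $|\omega_O|\le n^3$, and (7.1),
$$\|\bar O\|\ge\frac{|P_0|}{n^3}\ge\frac{\operatorname{vol}(O)}{2n^3\operatorname{vol}B_X(s)} .\qquad∎$$

The reverse inequality $\|\bar O\|\le C(X)\operatorname{vol}(O)$ holds for every lattice. To see this, apply Gromov's volume bound [Gr] for relative simplicial volume to a finite manifold cover, cone off the boundary of a relative cycle, and push forward to $\bar O$.

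**Proof of Theorem A.** Let $\theta$ be the composite $\Gamma\to\pi_1(O)\to\pi_1(Z)\to Q$. The natural map $\Gamma\to\pi_1(\bar O)$ is onto, so $\theta(\Gamma)$ is the monodromy group of $E$. By Lemma 7.1, $[\omega]$ restricts nontrivially to $\theta(\Gamma)$. By transfer, it restricts nontrivially to every finite index subgroup of $\theta(\Gamma)$. Since $n\ge2$, no such subgroup is free.

Suppose that $\Gamma'<\Gamma$ has finite index and is $(m,r)$-generated. An element of translation length at most $r$ moves some point by less than $L$, so it lies in $\ker\theta$ by Proposition 5.2(i). Hence $\theta(\Gamma')$ is generated by $m$ elements. Its nontrivial elements move every point of $W$ by more than $L>C_m\delta$. By (KW) it is free, a contradiction. ∎

**Proof of Corollary C.**

(1) By Armstrong's theorem [Ar] and van Kampen's theorem, the kernel of $\Gamma\to\pi_1(\bar O)$ is generated by elliptic and parabolic elements. If $\pi_1(\bar O)$ is generated by $m$ elements, then $\Gamma$ is $(m,0)$-generated. If $\pi_1(\bar O)$ is finite, the kernel is a $(0,0)$-generated subgroup of finite index. In both cases Theorem A applies. The statement for $\pi_1(O)$ follows because it surjects onto $\pi_1(\bar O)$.

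(2) If $O$ is a link complement in $M$, then $\pi_1(M)$ is the quotient of $\Gamma$ by the conjugates of the meridians, which are parabolic. If $M$ has Heegaard genus at most $g$, then $\Gamma$ is therefore $(g,0)$-generated.

(3) Apply Theorem A to a maximal lattice containing the given one.

(4) Here $\bar O$ is the Baily–Borel compactification, a normal projective variety. If it is unirational, a smooth projective resolution is simply connected by Serre's theorem [Se]. The fundamental group of a resolution surjects onto that of a normal variety, so (1) applies.

(5) A triangulation gives a fundamental cycle whose $\ell^1$-norm is its number of top-dimensional simplices. Apply Theorem B. ∎

**Remarks.** Both hypotheses of Theorem A are needed. The modular group has infinitely many noncongruence finite index subgroups of genus zero. In higher rank, infinitely many congruence subgroups of $\mathrm{SL}_3(\mathbb Z)$ contain torsion, and by the normal subgroup theorem their torsion generates a subgroup of finite index. The proof given here does not provide an explicit list of the exceptional lattices.
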